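\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The minimum output entropy is not weakly additive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ and $\epsilon>0$ we construct a finite dimensional quantum channel $\Phi$ with $0<H_{\min}(\Phi^{\otimes n})\le(1+\epsilon)H_{\min}(\Phi)$, where $H_{\min}$ is the minimum output von Neumann entropy. For each $n$ this is the largest possible relative violation of additivity. In particular, the regularized minimum output entropy is not bounded below by any fixed fraction of its one-copy value, in contrast with the R\'enyi entropies of every order $p>1$. It follows that strong superadditivity of the entanglement of formation fails by the maximal factor $n$ for $n$ pairs, and that the optimal weak multiplicativity exponent of maximal output $p$-norms tends to zero as $p\downarrow1$. The construction combines fermions, Hecke operators on affine buildings and the polynomial Freiman-Ruzsa theorem.
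\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Much of the difficulty of quantum Shannon theory lies in passing from one use of a channel to many. The simplest quantity for which this difficulty arises is the minimum output entropy (shortly, MOE) $H_{\min}$. Shor \cite{Sh} showed that its additivity is equivalent to that of the Holevo capacity and of the entanglement of formation, and Hastings \cite{Ha} showed that it is not additive. Since then one has wanted to know how much $H_{\min}(\Phi)$ still says about $H_{\min}(\Phi^{\otimes n})$. The general bounds are
\begin{equation}\label{eq:trivial}
H_{\min}(\Phi)\le H_{\min}(\Phi^{\otimes n})\le nH_{\min}(\Phi).
\end{equation}

Brannan, Collins, Lee and Youn \cite{BCLY} approached additivity through representation theory. They found the asymptotic MOE of Temperley-Lieb channels and computed the outputs of their tensor products on covariant entangled states, but saw no violation. Other methods have produced two-copy violations of almost one bit \cite{BCN}, unbounded ones \cite{Wa}, and explicit ones \cite{SG,CLW}. By \eqref{eq:trivial}, however, entangling two copies can save at most half of the entropy.

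This leaves room for a weak form of additivity. Write $H_{p,\min}$ for the minimum output R\'enyi entropy of order $p$, so that $H_{1,\min}=H_{\min}$. When it is positive, the {\it additivity rate} of Fukuda and Nechita \cite{FN} is
\[
\alpha_p(\Phi)=\inf_{n\ge1}\frac{H_{p,\min}(\Phi^{\otimes n})}{nH_{p,\min}(\Phi)},\qquad\text{and we put}\qquad \alpha_p=\inf_\Phi\alpha_p(\Phi).
\]
Weak additivity is the statement $\alpha_p>0$. Montanaro \cite{Mo} raised this question for $p>1$, lower bounds for random channels were obtained in \cite{Mo,FN}, and Fukuda \cite{Fu} asked whether non-additivity is essentially a two-copy phenomenon. Recently Guo, Yao and Zhou \cite{GYZ} proved that $\alpha_p>0$ for all $p>1$ and that $\alpha_p=1/2$ for $p=2,3,\dots,\infty$, matching the examples of \cite{HW}. (For $p=\infty$ they report concurrent work of Nilsson.) The order that governs classical communication is $p=1$. To our knowledge, no channel with $\alpha_1(\Phi)<1/2$ was known.

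We show that weak additivity fails at $p=1$, and indeed that the lower bound in \eqref{eq:trivial} is sharp.

\begin{thm}\label{thm:main}
For every $n\ge2$ and $\epsilon>0$ there is a finite dimensional quantum channel $\Phi$ such that
\[
H_{\min}(\Phi)\ge1/\epsilon\qquad\text{and}\qquad H_{\min}(\Phi^{\otimes n})\le(1+\epsilon)H_{\min}(\Phi).
\]
\end{thm}

Table \ref{tab} places this theorem and its consequences (Corollary \ref{cor}) next to earlier work.

\begin{table}[h!]
\caption{Summary of results.}\label{tab}
\begin{tabular}{l|c|c}
{\bf Quantity}&{\bf Earlier work}&{\bf This paper}\\ \hline
$\inf_\Phi H_{\min}(\Phi^{\otimes n})/H_{\min}(\Phi)$&$<n$ \cite{Ha}&$1$\\ \hline
$\alpha_1$&$<1$ \cite{Ha}&$0$\\ \hline
$\alpha_p$ for $p>1$&$0<\alpha_p\le1/2$ \cite{GYZ,HW}&$\alpha_p\to0$ as $p\downarrow1$\\ \hline
Strong superadditivity, $n$ pairs&fails \cite{Sh,Ha}&fails by the factor $n-\epsilon$
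\end{tabular}
\end{table}

We do not use the customary pairing of a channel with its complex conjugate. The proof rests on three phenomena.
\begin{itemize}
\item Two parties can share an almost unentangled fermionic state on $n$ sites from which removing a pair of particles gives the same vector, whichever site they are removed from. The removal creates about $\log m$ ebits, where $m$ is the number of modes. These ebits are paid for once, but every site can detect them, provided that it holds a small quantum control register.
\item The control register cannot be cloned. We give each site a substitute, built from what we call {\it flags}. A flag is a pair of weakly entangled vectors that look almost the same on one subsystem. They are nevertheless distinguished there by two positive operators, which behave as a measurement on all vectors of far larger Schmidt rank.
\item Flags exist. They come from the character ring of $U(N)$, realized by Hecke operators in such a way that a column of a Young diagram needs little entanglement, while a long row cannot be detected without a great deal of it.
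\end{itemize}

Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:fermion} treats the fermionic system. Section \ref{sec:rank} converts the rank of binary matrices into entanglement, and section \ref{sec:flag} uses this to construct flags. Section \ref{sec:main} assembles the channel and derives the consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum channels and bipartite systems}

Logarithms are to base two, $H$ is the von Neumann entropy, and $H_{\min}(\Phi)=\min_\rho H(\Phi(\rho))$. The minimum is attained at a pure state. The letter $C$ denotes constants that may change from line to line.

A {\it bipartite system} is a finite dimensional Hilbert space $H_A\otimes H_B$. Tensor products of bipartite systems are bipartite, by grouping the $A$ factors and the $B$ factors. Any register whose side is not specified belongs to $A$. For a unit vector $\psi$ put $E(\psi)=H(\Tr_B|\psi\ra\la\psi|)$. We write $\sr$ for the Schmidt rank of a vector or of an operator, that is, the least number of elementary tensors of which it is a sum. For an operator $T$ put
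\[
\|T\|_\times=\sup|\la\alpha'\otimes\beta',T(\alpha\otimes\beta)\ra|,
\]
the supremum being over unit vectors. Schmidt decomposition gives
\begin{equation}\label{eq:sr}
|\la v,Tw\ra|\le\sqrt{\sr v\cdot\sr w}\;\|T\|_\times\|v\|\|w\|.
\end{equation}
If $S$ acts on another bipartite system, of dimension $d$, then
\begin{equation}\label{eq:tensor}
\|T\otimes1\|_\times=\|T\|_\times,\qquad\|T\otimes S\|_\times\le d^2\|S\|\|T\|_\times .
\end{equation}
For the first formula, partial traces contract the trace norm. For the second, expand $S$ in matrix units. Finally, let $\psi^{[r]}$ be the sum of the $\lfloor r\rfloor$ largest Schmidt terms of a unit vector $\psi$. The $j$-th eigenvalue of a state is at most $1/j$, so
\begin{equation}\label{eq:trunc}
\|\psi-\psi^{[r]}\|^2\le E(\psi)/\log r\qquad(r>1).
\end{equation}

The following form of Shor's channel extension \cite{Sh} adds a linear penalty to the entanglement entropy. A superscript $(s)$ indicates action on the $s$-th tensor factor, which we call {\it site} $s$.

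\begin{lem}\label{lem:shor}
Let $Q\ge0$ act on a bipartite system $\mc H$, and let $n\ge1$. There is a channel $\Phi$ with input space $\mc H$ such that, for all $k\le n$ and all unit vectors $\psi\in\mc H^{\otimes k}$,
\[
\Big|H\big(\Phi^{\otimes k}(|\psi\ra\la\psi|)\big)-E(\psi)-\sum_{s=1}^k\la\psi,Q^{(s)}\psi\ra\Big|\le1 .
\]
\end{lem}
\begin{proof}
Put $\kappa=\|Q\|+1$. For a large integer $D$ let $p=\kappa/\log D$ and
\[
\Phi(\rho)=(1-p)\Tr_B\rho\ \oplus\ p\Tr(\rho Q/\kappa)\frac{1_D}{D}\ \oplus\ p\Tr(\rho(1-Q/\kappa)).
\]
Define $\Phi'$ by replacing $1_D/D$ with the scalar $1$. The output entropy of $\Phi^{\otimes k}$ exceeds that of $\Phi'^{\otimes k}$ by exactly $\sum_s\la\psi,Q^{(s)}\psi\ra$. The output dimension of $\Phi'$ does not depend on $D$, and $\Phi'\to\Tr_B\oplus\,0\oplus0$ as $D\to\infty$.
\end{proof}

\subsection{Additive combinatorics}

We use the Balog-Szemer\'edi-Gowers theorem \cite[Section 2.5]{TV} and the polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} in the following combined form.

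\begin{thm}\label{thm:pfr}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and suppose that a nonempty set $S\subseteq\F_2^N$ contains at least $|S|^3/K$ ordered quadruples with sum zero. Then there are a subspace $W$ with $|W|\le|S|$ and a vector $a$ such that $|S\cap(W+a)|\ge K^{-C}|S|$.
\end{thm}

\subsection{Lattices and Hecke operators}\label{subsec:hecke}

Let $dz$ be the Haar probability measure of a torus. On $\T^N$ put $\Delta(z)=\prod_{i<j}(z_i-z_j)$ and $d\mu=|\Delta|^2dz/N!$. Let $\mc P_L$ be the space of symmetric Laurent polynomials with all exponents in $[-L,L]$.

Put $\K=\F_q((1/t))$ and $\mc O=\F_q[[1/t]]$, and let $\mc X$ be the set of $\mc O$-lattices in $\K^N$. Lattices $\fa,\fa'$ are in {\it position} $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$ if $\fa$ has a basis $(e_i)$ such that $(t^{-\lambda_i}e_i)$ is a basis of $\fa'$. Let $T_\lambda$ be the adjacency operator of this relation. The relation and its reverse have the same finite valency. Put $|\lambda|_\infty=\max_i|\lambda_i|$. The Satake isomorphism and Macdonald's Plancherel formula \cite{Ma1}, \cite[Chapter V]{Ma2} give the following.

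\begin{thm}\label{thm:satake}
The $T_\lambda$ span a commutative $*$-algebra. It is $*$-isomorphic to the algebra of symmetric Laurent polynomials on $\T^N$, in such a way that $\operatorname{span}\{T_\lambda:|\lambda|_\infty\le L\}$ corresponds to $\mc P_L$. The coefficient of $T_0$ in an element is its integral against the probability measure
\[
d\mu_q\ \propto\ \prod_{i\ne j}(1-q^{-1}z_i/z_j)^{-1}\,d\mu .
\]
\end{thm}

In particular the $T_\lambda$ are orthogonal in $L^2(\mu_q)$. For fixed $N$, we have $d\mu_q/d\mu\to1$ uniformly as $q\to\infty$.

\section{A fermionic excitation shared by many sites}\label{sec:fermion}

\subsection{Estimates for Majorana operators}

A {\it Majorana family} consists of pairwise anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_m$. Let $\gamma_S$ be the ordered product over $S\subseteq\{1,\dots,m\}$. For a formal polynomial $A=\sum c_S\gamma_S$ put $|A|_2=(\sum|c_S|^2)^{1/2}$. The next bound is known \cite{Li,ACKK}, and we include a short proof.

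\begin{lem}\label{lem:even}
If $A$ involves only monomials of even degree at most $l$, then $\|A\|\le C_lm^{l/4}|A|_2$. Hence, for even $l$ and any operator $x$,
\begin{equation}\label{eq:even}
\sum_{|S|=l}|\Tr(x\gamma_S)|^2\le C_lm^{l/2}\|x\|_1^2 .
\end{equation}
\end{lem}
\begin{proof}
We may assume that $A$ is homogeneous of even degree $l$ with real coefficients. For a unit vector $\alpha$ put $v_S=c_S\gamma_S\alpha$ and
\[
b_i=\sum_{|S\cap T|=i}\la v_S,v_T\ra,\qquad f_j=\sum_{|U|=j}\Big\|\sum_{S\supseteq U}v_S\Big\|^2=\sum_i\binom ijb_i .
\]
Thus $b_j=\sum_{i\ge j}(-1)^{i-j}\binom ijf_i$. If $|S\cap T|$ is odd, then $\gamma_S$ and $\gamma_T$ anticommute. So for odd $j$ we have $b_j=0$, and therefore $f_j\le C_l\sum_{i>j}f_i$. For every $j<l$, the identity $(l-j)\sum_{S\supseteq U}v_S=\sum_{k\notin U}\sum_{S\supseteq U\cup\{k\}}v_S$ and Cauchy-Schwarz give $f_j\le C_lmf_{j+1}$. Descend from $j=l$, using the second bound only for even $j$. We obtain $\|A\alpha\|^2=f_0\le C_lm^{l/2}f_l=C_lm^{l/2}|A|_2^2$. Duality gives \eqref{eq:even}.
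\end{proof}

Given Majorana families $(\gamma_k)$ on $H_A$ and $(\gamma'_k)$ on $H_B$, we call
\[
\Theta=m^{-1/2}\sum_{k=1}^m\gamma_k\otimes\gamma'_k
\]
a {\it pairing operator}. Its summands are commuting involutions, so
\begin{equation}\label{eq:power}
\Theta^{2p}=\sum_{l=0,2,\dots,2p}c_l\,m^{-l/2}\sum_{|S|=l}\gamma_S\otimes\gamma'_S,\qquad0\le c_l\le C_p .
\end{equation}
By \eqref{eq:even} and Cauchy-Schwarz, it follows that
\begin{equation}\label{eq:moment}
\|\Theta^{2p}\|_\times\le C_p\quad\text{for all }m.
\end{equation}

\begin{lem}\label{lem:fourth}
If $\sr v\le m^{1/18}$, then $\|\Theta^2v\|\le C\|v\|$.
\end{lem}
\begin{proof}
Let $\|v\|=1$ and $r=\sr v$. Compress $\Theta^4$ on side $A$ to the Schmidt support of $v$. The result is $T=\sum_{a=1}^{r^2}E_a\otimes B_a$, where $(E_a)$ is the standard orthonormal basis of self-adjoint $r\times r$ matrices and the $B_a$ are self-adjoint. Since $\|E_a\|_1\le2$, formulas \eqref{eq:even} and \eqref{eq:power} show that $B_a$ has homogeneous parts $B_{a,l}$, $l=0,2,4$, with $|B_{a,l}|_2\le Cm^{-l/4}$.

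For polynomials of degree at most four we have $|AB|_2\le C|A|_2|B|_2$. Indeed, the coefficient of $\gamma_U$ in $AB$ is the sum, over the splittings $U=U_1\sqcup U_2$, of $\sum_W\pm a_{U_1\sqcup W}b_{U_2\sqcup W}$, and Cauchy-Schwarz applies. Disjoint even monomials commute, so $[B_{a,l},B_{b,l'}]$ has degree at most $l+l'-2$. Lemma \ref{lem:even} now gives
\[
\|B_a\|\le C,\qquad\|[B_a,B_b]\|\le C\kappa,\qquad\text{where }\kappa=m^{-1/2}.
\]

Starting from $v$, measure $B_1,B_2,\dots$ in turn, using the Kraus operators $(\pi s^2)^{-1/4}e^{-(B_a-t_a)^2/2s^2}$ with outcomes $t_a\in\mathbb R$, where $s=\kappa^{1/3}$. Averaged over its outcome, the $a$-th measurement maps an observable $Y$ to $\mathbb E\,e^{igB_a/s}Ye^{-igB_a/s}$, where $g$ is a centered Gaussian of variance $1/2$. This differs from $Y$ in norm by at most $\|[B_a,Y]\|/s$. Hence the mean of $T$ changes in total by at most $Cr^4\kappa/s$.

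Just after the $a$-th measurement, $(B_a-t_a)^2$ has mean $s^2/2$, and $\mathbb E|t_a|\le C$. The later measurements change this mean by at most $Cr^2\kappa/s$. So the variance of $B_a$ in the final random state has expectation at most $Cr^2\kappa^{2/3}$. In that state we have $|\la E_a\otimes B_a\ra-\la E_a\ra\la B_a\ra|\le(\operatorname{Var}B_a)^{1/2}$ and $\sum_a\la E_a\ra\la B_a\ra\le\|\Theta^4\|_\times$. Therefore
\[
\la v,\Theta^4v\ra\le C+Cr^3\kappa^{1/3}+Cr^4\kappa^{2/3}\le C.\qedhere
\]
\end{proof}

Next we show that $\|\Theta\|_\times$ stays of order $m^{-1/2+o(1)}$ after tensoring with any contraction of polynomial dimension.

\begin{lem}\label{lem:aux}
Let $S$ act on another bipartite system, of dimension $d$. For every integer $p\ge1$,
\[
\|\Theta\otimes S\|_\times\le C_p\,d^{1/(2p)}\sqrt{\frac{\log(2m)}{m}}\,\|S\| .
\]
\end{lem}
\begin{proof}
By polarization on each side, it suffices to bound the expectation in a unit product vector $\alpha\otimes\beta$. Let $\alpha=\sum_j\sqrt{\sigma_j}\,e_j\otimes f_j$ be the Schmidt decomposition between $H_A$ and the auxiliary factor. It has at most $d$ terms. Put $\sigma=\operatorname{diag}(\sigma_j)$ and $X_k=\sigma^{1/4}[\la e_{j'},\gamma_ke_j\ra]_{j,j'}\sigma^{1/4}$. Then $X_k$ is self-adjoint and $\Tr_{H_A}(\gamma_k|\alpha\ra\la\alpha|)=\sigma^{1/4}X_k\sigma^{1/4}$. Define $X'_k$ from $\beta$ in the same way. By H\"older's inequality, the expectation has modulus at most
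\[
m^{-1/2}\|S\|\,\Big\|\sum_kX_k\otimes X_k'\Big\|_2\le m^{-1/2}\|S\|\,\|G\|_2^{1/2}\|G'\|_2^{1/2},
\]
where $G_{kl}=\Tr(X_kX_l)$ and $G'_{kl}=\Tr(X'_kX'_l)$.

The matrix $G$ is real and positive. To estimate $\|G\|_2$ we may rotate the Majorana family so that $G$ is diagonal, with entries $g_1\ge g_2\ge\cdots$. For $\omega=\sum_j\sqrt{\sigma_j}\,e_j\otimes\bar e_j$ we have $g_k=\la\omega,(\gamma_k\otimes\bar\gamma_k)\omega\ra$. Let $\Theta_s=s^{-1/2}\sum_{k\le s}\gamma_k\otimes\bar\gamma_k$. By \eqref{eq:sr} and \eqref{eq:moment},
\[
\sqrt s\,g_s\le\la\omega,\Theta_s\omega\ra\le\la\omega,\Theta_s^{2p}\omega\ra^{1/(2p)}\le(C_pd)^{1/(2p)}.
\]
Thus $\|G\|_2^2\le C_pd^{1/p}\log(2m)$, and the same holds for $G'$.
\end{proof}

\subsection{The shared state}

Fix $n\ge2$ and $J\ge1$. Consider the fermionic Fock space with annihilation operators $a_{ik}$, where $1\le i\le J$ and $1\le k\le m$. Let $\mc F$ be the bipartite system formed by two copies of it, and put
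\[
D_i=\frac n{\sqrt m}\sum_{k=1}^ma_{ik}\otimes a_{ik},\qquad\mc N=\frac1J\sum_{i=1}^JD_i^*D_i .
\]
Splitting each $a_{ik}$ into real and imaginary parts gives $D_i=\frac n{\sqrt8}(\Theta_i+\sqrt{-1}\,\Theta_i')$, where $\Theta_i,\Theta_i'$ are pairing operators with $2m$ terms. We also have $\|[D_i^*,D_i]\|\le n^2$ and $D_i^*D_i=\frac{n^2}8(\Theta_i^2+\Theta_i'^2)+\frac12[D_i^*,D_i]$. By Lemma \ref{lem:fourth},
\begin{equation}\label{eq:N}
\|\mc Nv\|\le Cn^2\|v\|\qquad\text{if }\sr v\le m^{1/18}.
\end{equation}
Here $v$ may lie in the tensor product of $\mc F$ with any bipartite system.

The next proposition is a two-sided relative of the extendibility of the antisymmetric state \cite{CSW}.

\begin{prop}\label{prop:shared}
There is a unit vector $\varphi\in\mc F^{\otimes n}$ with $\sr\varphi\le2^n$ such that $D_i^{(s)}\varphi$ does not depend on the site $s$. Moreover, with a constant $C_n$ depending only on $n$,
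\[
\|(\mc N^{(s)}-1)\varphi\|^2\le C_n/J\qquad\text{and}\qquad\|w^{(s)}\varphi\|\le C_n
\]
for every word $w$ of length at most three in the $D_i$ and $D_i^*$.
\end{prop}
\begin{proof}
On one side, let $\Gamma_s$ be the parity operator of site $s$. The operators $c_{s,ik}=\Gamma_1\cdots\Gamma_{s-1}a_{ik}^{(s)}$ satisfy the canonical anticommutation relations. Let $\Omega$ be the unit vector obtained by applying all the operators $n^{-1/2}\sum_sc_{s,ik}^*$ to the vacuum. Each of them anticommutes with every difference $c_{s,ik}-c_{t,ik}$, so $c_{s,ik}\Omega$ does not depend on $s$. Let
\[
\Pi=\prod_s\frac{1+\Gamma_s\otimes\Gamma_s}2,\qquad\varphi=\frac{\Pi(\Omega\otimes\Omega)}{\|\Pi(\Omega\otimes\Omega)\|}.
\]
Expanding $\Pi$ shows that $\sr\varphi\le2^n$. It also shows that $\|\Pi(\Omega\otimes\Omega)\|^2\ge2^{-n}$, since each term has nonnegative expectation.

Put $\tilde D_i^{(s)}=nm^{-1/2}\sum_kc_{s,ik}\otimes c_{s,ik}$. Both $D_i^{(s)}$ and $\tilde D_i^{(s)}$ commute with $\Pi$, and they agree on its range. This proves the first assertion. At the cost of a factor $2^n$, it also reduces the estimates to the same ones for $\tilde D_i^{(s)}$ and $\Omega\otimes\Omega$.

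For fixed $s$, the contractions $d_{ik}=c_{s,ik}\otimes c_{s,ik}$ generate commuting $*$-algebras, which are independent in the state $\Omega\otimes\Omega$. They satisfy $\la d_{ik}\ra=0$ and $\la d_{ik}^*d_{ik}\ra=n^{-2}$. Hence the $*$-moments of the $\tilde D_i^{(s)}$ of order at most six are bounded in terms of $n$. The $J$ operators $\tilde D_i^{(s)*}\tilde D_i^{(s)}$ are independent with mean one, so their average has variance at most $C_n/J$.
\end{proof}

\section{Entangling representations of the rank metric}\label{sec:rank}

In this section we represent binary matrices by bipartite unitaries. Matrices of low rank give unitaries of low Schmidt rank, while invertible matrices give unitaries that strongly entangle every product vector.

\begin{thm}\label{thm:rank}
There is an absolute constant $c>0$ with the following property. For every large $M$, the additive group of $M\times M$ matrices over $\F_2$ has a unitary representation $X\mapsto V_X$ on a bipartite system of dimension at most $2^{3M^2}$ such that
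\[
\sr V_X\le2^{8M\rank X}\ \text{ for all }X,\qquad\|V_X\|_\times\le2^{-cM^2}\ \text{ for all invertible }X.
\]
\end{thm}

\subsection{Quadratic phases in the Bell basis}

Let $d=2^\nu$, let $\omega$ be the standard symplectic form on $\F_2^{2\nu}$, and let $P_u$, $u\in\F_2^{2\nu}$, be the self-adjoint Pauli operators on $\C^d$. For a state $\xi$ put $\hat\xi(u)=\Tr(\xi P_u)$, so that $\sum_u\hat\xi(u)^2\le d$. The Bell basis consists of the vectors $e_z=(P_z\otimes1)\,d^{-1/2}\sum_j|jj\ra$. The product operator $P_u\otimes\bar P_u$ multiplies $e_z$ by $(-1)^{\omega(u,z)}$.

For a quadratic form $f$ on $\F_2^{2\nu}$ define $U_fe_z=(-1)^{f(z)}e_z$. The polar form $\beta(u,z)=f(u+z)+f(u)+f(z)$ is alternating, and we write $\beta(u,z)=\omega(Tu,z)$. Since $P_u\otimes1$ maps $e_z$ to a multiple of $e_{z+u}$, we have
\begin{equation}\label{eq:clifford}
U_f(P_u\otimes1)U_f=P_{u+Tu}\otimes\bar P_{Tu}\quad\text{up to a phase.}
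\end{equation}
Call $\beta$ {\it regular} if $\beta$ and $\beta+\omega$ have corank at most $4\sqrt\nu$. Call $\beta,\beta'$ {\it compatible} if there is a subspace $U$ of dimension $\lceil0.9\nu\rceil$ such that $U$, $TU$ and $T'U$ are all isotropic for $\omega$.

The use of Theorem \ref{thm:pfr} in the next lemma follows work on tolerant testing of stabilizer states \cite{AD,BDH}.

\begin{lem}\label{lem:orth}
There is an absolute constant $c_0>0$ such that the following holds for large $\nu$. Suppose that the polar forms of $f$ and $f'$ are regular and not compatible. Let $\theta,\theta'$ be unit product vectors, and let $\xi,\xi'$ be the $A$-marginals of $U_f\theta$ and $U_{f'}\theta'$. Then $\Tr(\xi\xi')\le2^{-c_0\nu}$.
\end{lem}
\begin{proof}
By \eqref{eq:clifford} there are states $\sigma,\tau$ with $|\hat\xi(u)|=|\hat\sigma(u+Tu)||\hat\tau(Tu)|$. Cauchy-Schwarz and regularity give $\sum_u|\hat\xi(u)|\le Rd$, where $R=2^{4\sqrt\nu}$. The same holds for $\xi'$. Assume that $t=\Tr(\xi\xi')>0$, and put
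\[
\lambda=t/(4R),\qquad S=\{u:|\hat\xi(u)|\ge\lambda,\ |\hat\xi'(u)|\ge\lambda\}.
\]
From $td=\sum_u\hat\xi(u)\hat\xi'(u)\le|S|+2\lambda Rd$ we get $|S|\ge\lambda d$.

The self-adjoint operator $Y=\sum_{u\in S}\operatorname{sgn}(\hat\xi(u))P_u$ has norm at least $\lambda|S|$. On the other hand, $\Tr Y^4$ is at most $d$ times the number of quadruples in $S$ with sum zero. So there are at least $\lambda^5|S|^3$ such quadruples. Theorem \ref{thm:pfr} gives a subspace $W$ and a vector $a$ with
\[
|S\cap(W+a)|\ge\lambda^C|W|,\qquad|W|\ge\lambda^Cd .
\]

For each $L\in\{1,T,T'\}$ there is a state $\rho$ with $|\hat\rho(Lu)|\ge\lambda$ on $S$. Let $2j$ be the rank of the form $\omega(L\,\cdot,L\,\cdot)$ on $W$, and let $W_1$ be a complement of its radical. The operators $P_{Lu}$, $u\in W_1$, form an orthogonal basis of a unital copy of the $2^j\times2^j$ matrices. Hence $\sum_{u\in W_1}|\Tr(xP_{Lu})|^2\le2^j\|x\|_1^2$ for every $x$. Apply this with $x=\rho P_{La'}$ to each of the $4^{-j}|W|$ cosets $a'+W_1$ in $W+a$. We get
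\[
\lambda^{C+2}|W|\le\sum_{u\in W+a}\hat\rho(Lu)^2\le2^{-j}|W| .
\]
So each of the three radicals has codimension at most $C\log(1/\lambda)$ in $W$. Their intersection $U$ has dimension at least $\nu-C\log(1/\lambda)$, and $U,TU,T'U$ are isotropic. As the forms are not compatible, $\log(1/\lambda)\ge\nu/C$. Since $t=4R\lambda$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:random}
Two independent uniformly random alternating forms on $\F_2^{2\nu}$ are compatible with probability at most $2^{-0.21\nu^2+O(\nu)}$.
\end{lem}
\begin{proof}
Recall that $\F_2^h$ has at most $4\cdot2^{w(h-w)}$ subspaces of dimension $w$, and that a symplectic space of dimension $2j$ has $\prod_{i=1}^j(2^i+1)\le3\cdot2^{j(j+1)/2}$ Lagrangians. Put $h=\lceil0.9\nu\rceil$. There are thus at most $2^{0.59\nu^2+O(\nu)}$ isotropic subspaces $U$ of dimension $h$.

Fix one of them. If $TU$ is isotropic, then $\beta(U,U')=0$ for some Lagrangian $U'$. When $\dim(U\cap U')=w$, this amounts to $h\nu-w(w+1)/2$ independent linear conditions on $\beta$. The number of such $U'$ is at most
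\[
12\cdot2^{w(\nu-w)+(\nu-w)(\nu-w+1)/2}=12\cdot2^{\nu(\nu+1)/2-w(w+1)/2}.
\]
So $TU$ is isotropic with probability at most $2^{-0.4\nu^2+O(\nu)}$. Square this bound and sum over $U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}

A product vector may be adapted to one quadratic phase. We therefore let a second Bell label, which no product vector can determine, select the phase.

{\it Construction.} Put $\nu=M^2$, $\kappa=\lfloor\nu\min(c_0/14,1/400)\rfloor$ and $k=2^\kappa$. The proportion of $M\times M$ matrices of rank less than $0.9M$ is at most $4\cdot2^{-\nu/100}$. A union bound then gives a linear map $y\mapsto R_y$ from $\F_2^{2\kappa}$ to $M\times M$ matrices with $\rank R_y\ge0.9M$ for all $y\ne0$.

Choose two independent uniformly random linear isomorphisms $z\mapsto(a,b)$ and $z\mapsto(a',b')$ from $\F_2^{2\nu}$ to pairs of $M\times M$ matrices. Define
\[
f_{X,y}(z)=\tr(Xab)+\tr(Xa'R_yb'),\qquad V_X=\sum_y|e_y\ra\la e_y|\otimes U_{f_{X,y}},
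\]
where $(e_y)$ is the Bell basis of $\C^k\otimes\C^k$. Clearly $V_{X+X'}=V_XV_{X'}$.

If $X=vw^t$ has rank one, then $f_{X,y}(z)=(w^ta)(bv)+(w^ta')R_y(b'v)$. This depends on $z$ through $4M$ linear forms, and it is affine in $y$ once their values are fixed. So $(-1)^{f_{X,y}(z)}$ is a linear combination of at most $2^{8M}$ characters of $(y,z)$. Characters act as product operators, and $\sr$ is submultiplicative. This proves the first bound.

{\it Choice of the isomorphisms.} Let $X$ be invertible, and let $\beta_y$ be the polar form of $f_{X,y}$. The term $\tr(Xab)$ contributes a uniformly random nondegenerate alternating form. For $y\ne y'$, the form $\beta_y+\beta_{y'}$ is independent of that contribution, and is uniform among the forms of some fixed corank $2j$ with $j\le\nu/10$. The proportion of alternating forms of corank $2j$ is at least $0.4\cdot2^{-2j^2}$: require the leading block of size $2\nu-2j$ to be invertible and its Schur complement to vanish. Hence, with respect to the uniform distributions, $\beta_y$ has density at most $2.5$, and $(\beta_y,\beta_{y'})$ has density at most $7\cdot2^{0.02\nu^2}$.

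A uniform alternating form has corank at least $j$ with probability at most $4\cdot2^{-j(j-1)/2}$, by a union bound over subspaces of its radical. There are at most $2^{2\nu}$ triples $(X,y,y')$. By Lemma \ref{lem:random}, for large $M$ we can fix the isomorphisms so that, for every invertible $X$, all the $\beta_y$ are regular and no two of them are compatible.

{\it The second bound.} Let $X$ be invertible and let $\theta=\alpha\otimes\beta$ and $\theta'$ be unit product vectors. Write $\theta=\sum_ye_y\otimes\theta_y$, and similarly for $\theta'$. If $\alpha=\sum_j|j\ra\otimes\alpha_j$ and $\beta=\sum_j|j\ra\otimes\beta_j$, then
\[
\theta_y=k^{-1/2}\sum_{j=1}^k\zeta_j\,\alpha_j\otimes\beta_{\pi(j)}
\]
for some phases $\zeta_j$ and some permutation $\pi$ depending on $y$. Thus $\sr\theta_y\le k$. The Gram matrix of the $\beta_j$ is at most $1$, so the $A$-marginal of $\theta_y$ is at most $\rho/k$, where the state $\rho=\sum_j|\alpha_j\ra\la\alpha_j|$ does not depend on $y$.

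Put $v_y=U_{f_{X,y}}\theta'_y$, and let $\sigma_y$ be its $A$-marginal. Since $\sr\theta'_y\le k$, the operator $|\theta'_y\ra\la\theta'_y|$ is at most $k$ times a mixture of pure product states. Lemma \ref{lem:orth} gives $\Tr(\sigma_y\sigma_{y'})\le k^22^{-c_0\nu}\le k^{-12}$ for $y\ne y'$. Let $Q_y$ be the spectral projection of $\sigma_y$ on $[k^{-4},\infty)$. Then $\|Q_yQ_{y'}\|^2\le\Tr(Q_yQ_{y'})\le k^{-4}$. There are $k^2$ labels, so
\[
\Big\|\sum_yQ_y\Big\|\le\max_y\sum_{y'}\|Q_yQ_{y'}\|\le2,\qquad\text{whence}\qquad\sum_y\|Q_y\theta_y\|^2\le2/k .
\]
The Schmidt coefficients of $(1-Q_y)v_y$ are at most $k^{-2}$, and $\sum_y\|\theta_y\|\le k$. Therefore
\[
|\la\theta,V_X\theta'\ra|\le\sum_y\|Q_y\theta_y\|\|v_y\|+\sum_y\sqrt k\,\|\theta_y\|\,k^{-2}\le3k^{-1/2}.
\]
This proves Theorem \ref{thm:rank}.\qed

\section{Hecke operators and flags}\label{sec:flag}

The goal of this section is the following theorem. It is essential that $K$ does not depend on $\Lambda$.

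\begin{thm}\label{thm:flag}
For every $\delta\in(0,1)$ there is $K\ge1$ such that, for every $\Lambda\ge2$, there is $C$ with the following property. For all large $\ell$ there are bipartite systems $\mc L,\mc R$ of dimension at most $2^{C\ell}$, unit vectors $g_0,g_1\in\mc L\otimes\mc R$ with $\sr g_b\le2^\ell$, a unitary $U$ on $\mc R$, and operators $0\le W_0,W_1\le K$ on $\mc L$ such that
\begin{enumerate}
\item $\|Ug_1-g_0\|\le\delta$;
\item $\la g_b,W_{1-b}g_b\ra\le\delta$ for $b=0,1$;
\item $\pm(W_0+W_1-1)\le\delta+F_\pm$ for some self-adjoint $F_\pm$ with $\|F_\pm\|_\times\le2^{-\Lambda\ell}$.
\end{enumerate}
\end{thm}

We call these data a {\it flag} with parameters $(\delta,\Lambda,\ell)$. As always, $\sr$ refers to the cut between $A$ and $B$, and not to the cut between $\mc L$ and $\mc R$. We first build a commutative model, then make it finite, and finally apply Theorem \ref{thm:rank}.

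\subsection{A Fermi sea with one hole}

Functions on $(\T^N)^k$ are taken to be symmetric in each of the $k$ blocks of variables, and are integrated against $\mu^{\otimes k}$.

\begin{prop}\label{prop:sea}
For every $\delta>0$ there are $k$, $K$ and $\eta>0$ such that the following holds for all large $N$, with $L=\lfloor\eta N\rfloor$. There are $G_0,\dots,G_k\in\mc P_1^{\otimes k}$ of $L^2$-norm one and continuous functions $0\le W_0,W_1\le K$ such that $p_0=|G_0|^2$ and $p_1=\frac1k\sum_{a=1}^k|G_a|^2$ satisfy
\[
\int|p_0-p_1|<\delta,\qquad\int W_{1-b}\,p_b<\delta\quad(b=0,1),
\]
and such that $|\int(W_0+W_1)p-1|<\delta$ for every probability density $p\in\mc P_L^{\otimes k}$.
\end{prop}
\begin{proof}
{\it Step 1: two positions for the hole.} Let $\zeta_1=1$ and $\zeta_0=e^{2\pi i/(N+1)}$. Let $f_b$ be the function $\prod_j(\zeta_b-z_j)$, normalized in $L^2(\mu)$. Let $\mc K_b\subset L^2(\T)$ be the space of polynomials of degree at most $N$ that vanish at $\zeta_b$. Up to a phase, $f_b\Delta=\det[e_i(z_j)]$ for an orthonormal basis $(e_i)$ of $\mc K_b$. Expanding the determinants gives Andr\'eief's identity
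\begin{equation}\label{eq:andreief}
\int\prod_ju(z_j)\,|f_b|^2d\mu=\det\Big[\int u\,\bar e_ie_j\,dz\Big]_{i,j}.
\end{equation}
The one-point density of $|f_b|^2d\mu$ is $\sum_i|e_i(z)|^2=N+1-\phi(z/\zeta_b)$, where $\phi(z)=|1+z+\dots+z^N|^2/(N+1)$ is the Fej\'er kernel. Using $\ln|1-z|^2=-\sum_{j\ne0}z^j/|j|$, we find
\[
\int|f_1|^2\ln\frac{|f_1|^2}{|f_0|^2}\,d\mu=2\sum_{j=1}^N\Big(1-\frac j{N+1}\Big)\frac{1-\cos\frac{2\pi j}{N+1}}j\le2\pi^2 .
\]
So, under the law $|f_0|^2d\mu$, the variable $r=|f_1/f_0|^2$ satisfies $\mathbb Er=1$ and $\mathbb E[r1_{r>T}]\le21/\ln T$ for $T>1$.

We hide $f_1$ among copies of $f_0$, as in the convex split method \cite{ADJ}. Let $G_0=f_0^{\otimes k}$, and obtain $G_a$ by replacing the $a$-th factor with $f_1$. For independent copies $r_a$ of $r$, truncation at $T$ gives
\[
\int|p_0-p_1|=\mathbb E\Big|\frac1k\sum_ar_a-1\Big|\le\frac T{\sqrt k}+\frac{42}{\ln T}.
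\]
Fix $T$ and $k$, independently of $N$, so that this is less than $\delta$.

{\it Step 2: a quadrature rule.} Let $\eta$ be small, and put $N'=N+2L$. On $\T$ define
\[
\chi(z)=\Big|\frac1L\sum_{j=0}^{L-1}z^j\Big|^2,\qquad\kappa(z)=\frac\pi\eta1_{|\arg z|\le\eta},\qquad h(z)=1+\chi(z)\big(\kappa(z^{N'})-1\big)\ge0 .
\]
The Fourier coefficients of $h-1$ vanish at all frequencies $|j|\le N+L$. For $p\in\mc P_L$, the function $p|\Delta|^2$ has degree less than $N+L$ in each variable. Hence $R(z)=\prod_jh(z_j)$ satisfies
\begin{equation}\label{eq:quad}
\int Rp\,d\mu=\int p\,d\mu\qquad(p\in\mc P_L).
\end{equation}

Let $I=\{|\arg z|\le\eta/N'\}$. Put $w_1=\prod_j(h1_{\T\setminus I})(z_j)$ and $w_0=R-w_1\ge0$. By \eqref{eq:andreief}, $\int w_1|f_b|^2d\mu=\det(1-A_b)$, where $A_b$ is the compression to $\mc K_b$ of multiplication by $h1_I$. We have $0\le A_b\le1$, because $h$ compresses to the identity.

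On $I$ we have $\chi=1-O(\eta)$ and $\phi=(N+1)(1-O(\eta))$. Also $\int_Ih\,dz=(1-O(\eta))/N'$. Since the polynomial $1+z+\dots+z^N$ belongs to $\mc K_0$, we get
\[
\Tr A_1=\int_Ih\,(N+1-\phi)\,dz=O(\eta),\qquad\|A_0\|\ge\int_Ih\phi\,dz=1-O(\eta).
\]
Using $1-\Tr A_b\le\det(1-A_b)\le1-\|A_b\|$ and \eqref{eq:quad}, we conclude that
\begin{equation}\label{eq:wrong}
\int w_{1-b}|f_b|^2d\mu=O(\eta)\qquad(b=0,1).
\end{equation}

{\it Step 3: truncation.} Let $p\in\mc P_L$ be a probability density for $\mu$. Put $P=p|\Delta|^2/N!$ and $\rho_j(z_1,\dots,z_j)=\frac{N!}{(N-j)!}\int P\,dz_{j+1}\cdots dz_N$. As $P$ has degree less than $N'$ in each variable, integration over $z_j,\dots,z_N$ may be replaced by averaging over the regular $N'$-gon through any given point $z$. Where $P\ne0$, at most one of these variables equals $z$. Since $P\ge0$ is symmetric, this gives $\rho_j(z_1,\dots,z_{j-1},z)\le N'\rho_{j-1}(z_1,\dots,z_{j-1})$. Thus $\rho_j\le N'^j$.

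Now $h^2\le1+(\pi/\eta)^2\chi$ and $\int\chi\,dz=1/L$. Expanding the product yields
\[
\int R^2p\,d\mu\le\exp\Big(\frac{\pi^2N'}{\eta^2L}\Big)\le\exp(C\eta^{-3}).
\]
Multiply $w_0$ and $w_1$ by the indicator of $\{R\le K_0\}$, where $K_0=\eta^{-1}\exp(C\eta^{-3})$. This lowers $\int(w_0+w_1)p\,d\mu$ by at most $\eta$. Then approximate them in $L^1(\mu)$ by continuous symmetric functions with values in $[0,K_0]$. For fixed $N$ the densities $p$ are uniformly bounded. So we retain \eqref{eq:wrong}, and $\int(w_0+w_1)p\,d\mu=1+O(\eta)$ for all $p$.

Finally put $W_0=w_0^{\otimes k}$, $W_1=(w_0+w_1)^{\otimes k}-W_0$ and $K=(2K_0)^k$. Integrating one block at a time shows that the remaining errors are $O(k\eta)$. This is less than $\delta$ for small $\eta$.
\end{proof}

\subsection{A finite model in the rank metric}

A weight with $|\lambda|_\infty\le1$ has Euclidean length at most $\sqrt N$, while a weight with $|\lambda|_\infty>L$ has length at least $\eta N$. We now turn this gap into a gap between ranks of matrices.

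\begin{prop}\label{prop:finite}
For every $\delta>0$ there are $k$ and $K$ with the following property. For every $\tau>0$ there are a finite set $Y$, matrices $X(y)$, $y\in Y$, of a common size $M_0\times M_0$ over $\F_2$, and operators $G_0,\dots,G_k,W_0,W_1,F_\pm$ on $\ell^2(Y)$ such that
\begin{enumerate}
\item $\|G_a\|_2=1$, $\ 0\le W_b\le K$, $\ F_\pm=F_\pm^*$, and $\pm(W_0+W_1-1)\le\delta+F_\pm$;
\item the states $\rho_0=G_0G_0^*$ and $\rho_1=\frac1k\sum_{a=1}^kG_aG_a^*$ satisfy $\|\rho_0-\rho_1\|_1<\delta$ and $\Tr(W_{1-b}\rho_b)<\delta$;
\item $\rank(X(y)-X(y'))\le\tau M_0$ whenever some $G_a(y,y')\ne0$;
\item $X(y)-X(y')$ is invertible whenever $F_+(y,y')\ne0$ or $F_-(y,y')\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take the data of Proposition \ref{prop:sea}, with $N$ so large that $2k/(\eta\sqrt N)\le\tau$. Take for $q$ a power of two so large that its conclusions hold with $\mu_q$ in place of $\mu$, after renormalizing the $G_a$. This is possible because the inequalities are strict and the set of densities is compact.

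We use the $k$-th tensor power of the Hecke algebra. Its basis $T_\lambda$ is indexed by $k$-tuples of weights, and we write $\mu_q$ also for $\mu_q^{\otimes k}$. Call $\lambda$ {\it near} if $|\lambda|_\infty\le1$ and {\it far} if $|\lambda|_\infty>L$. Each $G_a$ is a combination of near $T_\lambda$.

{\it Step 1: the operators $F_\pm$.} Let $\Sigma$ be the compact space of $*$-characters of the algebra that are bounded on each $T_\lambda$ by its valency. The algebra has dense image in $C(\Sigma)$, and every $*$-representation obeying the same bounds extends to $C(\Sigma)$. By Theorem \ref{thm:satake}, the spectrum of the representation on $\ell^2(\mc X^k)$ is $(\T^N/S_N)^k$, so this is a closed subset of $\Sigma$. Extend $W_0,W_1$ to continuous functions $\Sigma\to[0,K]$.

Suppose that a probability measure $\sigma$ on $\Sigma$ annihilates every far $T_\lambda$. Put
\[
p=\sum_{|\lambda|_\infty\le L}\sigma(T_\lambda)\,\overline{T_\lambda}\big/\|T_\lambda\|^2_{L^2(\mu_q)}\in\mc P_L^{\otimes k}.
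\]
By orthogonality, $\sigma$ and $p\,d\mu_q$ agree on all $T_\lambda$, so they are equal. In particular $p$ is a probability density, and $|\sigma(W_0+W_1-1)|<\delta$. By the Hahn-Banach theorem there are real-valued finite combinations $F_\pm$ of far $T_\lambda$ such that
\begin{equation}\label{eq:cert}
\pm(W_0+W_1-1)\le\delta+F_\pm\quad\text{on }\Sigma .
\end{equation}

{\it Step 2: the set $Y$.} Let $\Gamma=GL_N(\F_q[t])$. By the Birkhoff-Grothendieck splitting theorem, its orbits on $\mc X$ are represented by the lattices $\bigoplus_it^{a_i}\mc O$ with $a_1\ge\dots\ge a_N$. The stabilizer of such a lattice is defined by $\deg\gamma_{ij}\le a_i-a_j$. It is therefore finite, of order at least $q^{a_1-a_N}$.

Give the orbit the mass $1/|\text{stabilizer}|$ and the degree $\sum a_i$. The total mass in each degree is finite, and depends only on the degree modulo $N$. Lattices in near position have degrees differing by at most $N$. Take a finite set $O'$ of orbits carrying almost all the mass in a long interval of degrees, and let $O\supseteq O'$ be the finite set of orbits of their near neighbours. For any given $\theta>0$ we can arrange that $(\operatorname{mass}O/\operatorname{mass}O')^k\le1+\theta$.

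Let $\Gamma_e$ be the kernel of reduction modulo $t^e$ on $\Gamma$. The Hecke operators, and hence $C(\Sigma)$, act on $L^2((\Gamma_e\backslash\mc X)^k)$, where points again have mass $1/|\text{stabilizer}|$. Let $Y'\subseteq Y$ be the finite sets of points all of whose coordinates lie over $O'$ and $O$ respectively.

Fix $r$. For large $e$, no nontrivial element of $\Gamma_e$ moves a lattice over $O$ to a lattice in position $|\lambda|_\infty\le r$ from it. Indeed, only finitely many elements of $\Gamma$ do this to the finitely many representatives, and the $\Gamma_e$ are normal and decrease to the trivial group. It follows that, for large $e$, the points of $Y$ have mass one and $|Y|\le(1+\theta)|Y'|$. It also follows that the diagonal entries over $Y$ of a fixed element $f$ of the Hecke algebra equal $\int f\,d\mu_q$. Let $P$ be the projection onto $\ell^2(Y')$. By density,
\begin{equation}\label{eq:trace}
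|Y'|^{-1}\Tr(PfP)\longrightarrow\int f\,d\mu_q\qquad(e\to\infty,\ f\in C(\Sigma)).
\end{equation}

The operators in the statement are $G_aP/\|G_aP\|_2$ and the compressions of $W_b$ and $F_\pm$ to $\ell^2(Y)$. Then (1) follows from \eqref{eq:cert}. Both $G_aP$ and $G_a^*P$ have range in $\ell^2(Y)$. So \eqref{eq:trace} gives $\|G_aP\|_2^2/|Y'|\to1$ and $\Tr(W_{1-b}\rho_b)\to\int W_{1-b}p_b\,d\mu_q$. For the same reason, $\|[G_a,P]\|_2^2\le2\theta|Y'|\,\|G_a\|_{C(\Sigma)}^2$. Hence $\rho_b$ is within $O(\sqrt\theta)+o(1)$ of $Pp_bP/|Y'|$ in trace norm. Moreover $\|P(p_0-p_1)P\|_1\le\Tr(P|p_0-p_1|P)$. So (2) holds if $\theta$ is small and $e$ is large.

{\it Step 3: the matrices.} For a free module $\fa$ of rank $N$, let $V(\fa)=\bigwedge\fa\otimes(\bigwedge\fa)^*$, where $\bigwedge$ denotes the full exterior algebra. Let $V_\K=V(\K^N)$ and $V_0=V(\F_q[t]^N)$. Suppose that two lattices $\fa,\fa'$ are in position $\lambda\in\mathbb Z^N$. In an adapted basis we see that $V(\fa)\cap V(\fa')$ has the same $\F_q$-codimension in $V(\fa)$ and in $V(\fa')$, namely
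\[
d(\lambda)=\frac12\sum_{S,S'\subseteq\{1,\dots,N\}}\Big|\sum_{i\in S}\lambda_i-\sum_{i\in S'}\lambda_i\Big|=\frac{4^N}2\,\mathbb E\Big|\sum_i\xi_i\lambda_i\Big| .
\]
Here the $\xi_i$ are independent and equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. By Jensen's inequality and Cauchy-Schwarz,
\begin{equation}\label{eq:gap}
\tfrac14\,4^N|\lambda|_\infty\le d(\lambda)\le\tfrac12\,4^N\sqrt N\,|\lambda|_\infty .
\end{equation}

For an integer $h$ consider the finite dimensional $\F_q$-space $Z(\fa)=V_0\cap t^hV(\fa)$. It depends $\Gamma$-equivariantly on $\fa$. Since $\K=\F_q[t]+\mc O$, for a given pair $\fa,\fa'$ and large $h$ we have $V_0+t^h(V(\fa)\cap V(\fa'))=V_\K$. Then $Z(\fa)$ maps onto $t^hV(\fa)/t^h(V(\fa)\cap V(\fa'))$, with kernel $Z(\fa)\cap Z(\fa')$. So this intersection has codimension $d(\lambda)$ in $Z(\fa)$, and likewise in $Z(\fa')$.

Choose $h$ so that this holds for all pairs with $\fa$ over $O$ whose position occurs as a component in some $G_a$ or $F_\pm$. These pairs form finitely many $\Gamma$-orbits. Require it also for the pairs formed by $\mc O^N$ and a representative of an orbit in $O$, so that all the $Z(\fa)$ over $O$ have the same dimension. Then take $e$ so large that reduction modulo $t^eV_0$ is injective on $Z(\fa)+Z(\fa')$ for all these pairs.

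The reduction of $Z(\fa)$ depends only on $\Gamma_e\fa$. Taking direct sums over the $k$ coordinates, we obtain subspaces $Z(y)$, $y\in Y$, of equal dimension in a common finite dimensional space. Put $s=4^{N-1}(L+1)$. By \eqref{eq:gap}, the codimension of $Z(y)\cap Z(y')$ in $Z(y)$ is at least $s$ for the pairs in (4). It is at most $k4^N\sqrt N/2\le\tau s$ for the pairs in (3).

Over a large finite extension of $\F_q$, the $Z(y)$ have a common complement. They are then graphs of matrices, and the above codimensions are the ranks of the differences. Enlarging the field if necessary, multiply on the left and right by generic matrices to get $s\times s$ matrices for which every difference of rank at least $s$ becomes invertible. Regard these as $\F_2$-linear maps. All sizes and ranks are multiplied by the same factor, and (3) and (4) follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flag}}

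Apply Proposition \ref{prop:finite} with $\delta^2$ in place of $\delta$ and with $\tau=c/(48\Lambda)$, where $c$ comes from Theorem \ref{thm:rank}. For large $\ell$ choose a multiple $M$ of $M_0$ with $2\Lambda\ell\le cM^2\le3\Lambda\ell$. Repeat each $X(y)$ along the diagonal to get an $M\times M$ matrix. Let $\mc L$ be the tensor product of $\ell^2(Y)$ with the space of the representation $V$, and let $D$ be the dimension of the latter. For an operator $T$ on $\ell^2(Y)$ put
\[
\tilde T=\sum_{y,y'}T(y,y')\,|y\ra\la y'|\otimes V_{X(y)-X(y')}.
\]
This is the conjugate of $T\otimes1$ by the unitary $\sum_y|y\ra\la y|\otimes V_{X(y)}$, so all operator inequalities are preserved. We use $\tilde W_b$ and $\tilde F_\pm$. As $Y$ and $F_\pm$ do not depend on $\ell$, Theorem \ref{thm:rank} gives, for large $\ell$,
\[
\|\tilde F_\pm\|_\times\le2^{-cM^2}\sum_{y,y'}|F_\pm(y,y')|\le2^{-\Lambda\ell},\qquad\sr\tilde G_a\le|Y|^22^{8\tau M^2}\le2^\ell/k .
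\]
Regard $D^{-1/2}\tilde G_a$ as a unit vector $v_a\in\mc L\otimes\mc L$. Put $\mc R=\mc L\otimes\C^k$, $g_0=v_0\otimes|1\ra$ and $g_1=k^{-1/2}\sum_{a=1}^kv_a\otimes|a\ra$. Then $\sr g_b\le2^\ell$, and the marginal of $g_b$ on $\mc L$ is $\tilde\rho_b/D$. This gives (2). By Uhlmann's theorem and the Fuchs-van de Graaf inequality, some unitary $U$ on $\mc R$ satisfies $\|Ug_1-g_0\|^2\le\|\rho_0-\rho_1\|_1<\delta^2$.\qed

\section{The minimum output entropy of tensor powers}\label{sec:main}

\subsection{The channel}

Fix $n\ge2$ and $0<\eta<1/100$. In this section the constants in $O(\eta)$ are absolute. We choose the other parameters in the following order.
\begin{itemize}
\item Put $\eps=\eta^5/n^4$.
\item Choose $J=2^b-1$ so that $C_n/J\le\eta^3/n$ in Proposition \ref{prop:shared}, and put $t=(n-1)b$.
\item Choose $\delta$ sufficiently small in terms of $n,\eta,J$, and let $K$ be given by Theorem \ref{thm:flag}.
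\item Put $\Lambda=(2K)^t/\eta^2$.
\end{itemize}
The number $m$ of modes tends to infinity last. We put $E_0=\eps\log m$ and $\ell=\eta E_0/(n^2b)$.

Take $t$ flags, indexed by the pairs $a=(r,j)$ with $1\le r\le n-1$ and $1\le j\le b$, and ordered in some way. Flag $a$ has parameters $(\delta,\Lambda_a,\ell)$, and we attach the index $a$ to its data, including the constant $C_a$. One site is the bipartite system
\[
\mc H=\mc F\otimes\C^{2^b}\otimes\bigotimes_a(\mc L_a\otimes\mc R_a).
\]
We call $\C^{2^b}$ the {\it control register}. Its basis is labelled by $\F_2^b$, which we identify with $\{0,1,\dots,J\}$ by binary expansion.

Put $S_a=W_{a,0}+W_{a,1}$, $S_{<a}=\bigotimes_{a'<a}S_{a'}$ and $S=\bigotimes_aS_a$. We have
\[
\pm(S_{<a}\otimes S_a-S_{<a})\le\delta S_{<a}+S_{<a}\otimes F_{a,\pm}.
\]
By \eqref{eq:tensor}, the last term has $\|\cdot\|_\times$-norm at most $(2K)^t2^{(2\sum_{a'<a}C_{a'}-\Lambda_a)\ell}$. As $\ell/\log m$ is constant, we can choose the $\Lambda_a$ successively, independently of $m$, so that this is at most $m^{-\Lambda-1}$ for large $m$. Using \eqref{eq:sr}, the smallness of $t\delta$ and induction on $a$, we obtain
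\begin{equation}\label{eq:iso}
\big|\la v,Sv\ra-\|v\|^2\big|\le\eta\|v\|^2\qquad\text{for all }v\in\mc H\text{ with }\sr v\le m^\Lambda .
\end{equation}

For $w\in\F_2^b$, let $W_w$ be the sum of the operators $\bigotimes_aW_{a,v_a}$ over all bit arrays $(v_a)$ such that $\sum_rv_{(r,j)}=w_j$ in $\F_2$ for each $j$. Let $\tau_w$ be translation by $w$ on the control register. Define
\[
\mc U=\sum_{u\in\F_2^b}|u\ra\la u|\otimes\bigotimes_{r,j}U_{(r,j)}^{\,u_j},\qquad\mc V\psi=\sum_w(\tau_w\otimes W_w^{1/2})\,\mc U\psi\otimes|w\ra .
\]
Thus $\mc V:\mc H\to\mc H\otimes\C^{2^b}$ acts trivially on $\mc F$ and satisfies $\mc V^*\mc V=S$. In particular $\|\mc V\|^2\le(2K)^t$.

Any vector containing $\mc F$ and the control register can be written as $|0\ra\otimes x+\sqrt\eps\sum_{i=1}^J|i\ra\otimes y_i$. We call $x$ and $y=(y_i)$ its {\it components}. Put $\mathbf Dx=(J^{-1/2}D_ix)_i$, so that $\mathbf D^*\mathbf D=\mc N$. Let $\mc Z$ be the linear map sending such a vector to $((\mc N-1)x,\ y-\mathbf Dx)$, and put
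\[
Q=\frac{E_0}{\eta^2}\,\mc V^*\mc Z^*\mc Z\mc V\ \ge\ 0 .
\]
Our channel $\Phi$ is the one that Lemma \ref{lem:shor} associates with $Q$ and $n$.

\subsection{The lower bound for one copy}

\begin{prop}\label{prop:lower}
For large $m$, every unit vector $\psi\in\mc H$ satisfies $E(\psi)+\la\psi,Q\psi\ra\ge(1-O(\eta))E_0$.
\end{prop}
\begin{proof}
We may assume that $e=E(\psi)/E_0\le1$ and $\la\psi,Q\psi\ra\le E_0$. The components $x,y$ of $\mc V\psi$ then satisfy
\begin{equation}\label{eq:constraint}
\|(\mc N-1)x\|\le\eta,\qquad\|y-\mathbf Dx\|\le\eta .
\end{equation}
Write $\psi_\theta=\psi^{[m^\theta]}$. By \eqref{eq:trunc}, $\|\psi-\psi_\theta\|^2\le\eps e/\theta$. For $\theta\le1$, apply \eqref{eq:iso} to $\psi_\Lambda-\psi_\theta$ and the bound on $\|\mc V\|$ to $\psi-\psi_\Lambda$. By the choice of $\Lambda$,
\begin{equation}\label{eq:tail}
\|\mc V(\psi-\psi_\theta)\|\le\sqrt{\eps e}\,\big((1+\eta)\theta^{-1/2}+\eta\big).
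\end{equation}
Let $x'$ be the first component of $\mc V\psi_\eta$, and let $y'$ be the second component of $\mc V\psi_{1-2\eta}$. Then
\begin{equation}\label{eq:close}
\|x-x'\|\le2\sqrt{\eps/\eta}=2\eta^2/n^2,\qquad\|y-y'\|\le(1+O(\eta))\sqrt e .
\end{equation}

By \eqref{eq:iso} and \eqref{eq:tail} with $\theta=\eta$, we have $\|x\|^2+\eps\|y\|^2=\|\mc V\psi\|^2=1+O(\eta)$. By \eqref{eq:constraint}, $\|\mathbf Dx\|^2=\la x,\mc Nx\ra=\|x\|^2+O(\eta)$, and so $\|y\|=O(1)$. Hence both $\|x\|$ and $\|\mathbf Dx\|$ equal $1+O(\eta)$.

The operator $\mc N$ commutes with $\mc V$, and $\sr(\mc N\psi_\eta)\le Jm^{2+\eta}\le m^\Lambda$. So \eqref{eq:iso} and \eqref{eq:N} give $\|\mc Nx'\|\le\|\mc V\mc N\psi_\eta\|\le Cn^2$. Therefore
\[
\|\mathbf D(x-x')\|^2\le\|x-x'\|\,(\|\mc Nx\|+\|\mc Nx'\|)=O(\eta^2).
\]
It follows that $\|\mathbf Dx'\|=1+O(\eta)$ and $\|y-\mathbf Dx'\|=O(\eta)$.

On the other hand,
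\[
\la y',\mathbf Dx'\ra=(\eps J)^{-1/2}\sum_{i=1}^J\big\la\psi_{1-2\eta},\big(D_i\otimes\mc V^*|i\ra\la0|\mc V\big)\psi_\eta\big\ra .
\]
The operator $\mc V^*|i\ra\la0|\mc V$ has bounded norm. It acts on the factors of $\mc H$ other than $\mc F$, whose total dimension is at most a fixed power of $m$. By \eqref{eq:sr} and Lemma \ref{lem:aux} with $p$ arbitrarily large,
\[
|\la y',\mathbf Dx'\ra|\le m^{(1-\eta)/2}\,m^{-1/2+o(1)}\longrightarrow0,
\]
uniformly in $\psi$. Hence $\|y-y'\|\ge\|\mathbf Dx'-y'\|-O(\eta)\ge1-O(\eta)$. By \eqref{eq:close}, $e\ge1-O(\eta)$.
\end{proof}

\subsection{An entangled input for $n$ copies}

\begin{prop}\label{prop:upper}
For large $m$ there is a unit vector $\Psi\in\mc H^{\otimes n}$ with
\[
E(\Psi)+\sum_{s=1}^n\la\Psi,Q^{(s)}\Psi\ra\le(1+O(\eta))E_0 .
\]
\end{prop}
\begin{proof}
Let $\varphi$ be as in Proposition \ref{prop:shared}. Put $\Psi_0=c'\varphi$ and $\Psi_i=c'\sqrt{\eps/J}\,D_i^{(s)}\varphi$, where $0<c'\le1$ is chosen so that $\sum_{i=0}^J\|\Psi_i\|^2=1$. These vectors do not depend on $s$.

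For a site $s$ and $u\in\F_2^b$, let $\gamma_s(u)=\bigotimes_{r,j}g_{(r,j),u_j}$. Here the flag vector with index $(r,j)$ occupies $\mc R_{(r,j)}$ at site $s$ and $\mc L_{(r,j)}$ at site $s+r$ modulo $n$. Thus site $s$ sends a flag for each bit of $u$ to each other site. Define
\[
\Psi=2^{-b(n-1)/2}\sum_{u^1,\dots,u^n\in\F_2^b}\Psi_{u^1+\dots+u^n}\otimes|u^1,\dots,u^n\ra\otimes\bigotimes_{s=1}^n\gamma_s(u^s).
\]

{\it Entanglement.} Split $\Psi$ according to whether $u^1+\dots+u^n$ is zero or not. The two parts have orthogonal supports on side $A$, so the $B$-marginal of $\Psi$ is the sum of their $B$-marginals. Their Schmidt ranks are at most $C2^{n^2b\ell}$ and $Cm2^{n^2b\ell}$, with $C$ independent of $m$. The second part has squared norm at most $\eps\la\varphi,\mc N^{(s)}\varphi\ra\le(1+\eta)\eps$. Hence
\[
E(\Psi)\le1+\log C+n^2b\ell+(1+\eta)\eps\log m\le(1+3\eta)E_0 .
\]

{\it Penalty.} Fix $s$. The operator $Q^{(s)}$ does not act on the other control registers, so we may condition on their values. Let $w_0$ be the sum of these values. The conditioned unit vector is the tensor product of the fixed vector $\bigotimes_{s'\ne s}\gamma_{s'}(u^{s'})$ with
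\[
\sum_i\Psi_i\otimes|i+w_0\ra\otimes\gamma_s(i+w_0).
\]
The operators $W_w$ of site $s$ act on the fixed vector. Let $\pi(w)$ be their expectations in it. By Theorem \ref{thm:flag} (3) and \eqref{eq:sr}, each $S_a$ has expectation at most $1+2\delta$. Together with Theorem \ref{thm:flag} (2), this gives $\pi(w_0)\le2$ and $\sum_{w\ne w_0}\pi(w)\le2t\delta$.

The unitary $\mc U$ of site $s$ turns $\gamma_s(i+w_0)$ into a unit vector $\gamma_i'$ with $\|\gamma'_i-\gamma_s(0)\|\le t\delta$, by Theorem \ref{thm:flag} (1). So applying $\mc Z\mc V$ at site $s$ produces a vector of squared norm
\begin{equation}\label{eq:penalty}
\sum_w\pi(w)\,\Big\|\mc Z\sum_i\Psi_i\otimes|i+w_0+w\ra\otimes\gamma'_i\Big\|^2 .
\end{equation}
By Proposition \ref{prop:shared}, all the norms $\|\mc Z(\Psi_i\otimes|i'\ra)\|$ are bounded in terms of $n,\eta,J$ alone. Moreover,
\[
\mc Z\sum_i\Psi_i\otimes|i\ra=\big(c'(\mc N^{(s)}-1)\varphi,\ 0\big),
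\]
which has squared norm at most $\eta^3/n$. Hence \eqref{eq:penalty} is at most $2\eta^3/n+C(n,\eta,J)\delta\le3\eta^3/n$, by the choice of $\delta$. Summing over $s$ gives $\sum_s\la\Psi,Q^{(s)}\Psi\ra\le3\eta E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:shor} and Propositions \ref{prop:lower} and \ref{prop:upper} give
\[
H_{\min}(\Phi)\ge(1-O(\eta))E_0-1,\qquad H_{\min}(\Phi^{\otimes n})\le(1+O(\eta))E_0+1 .
\]
Choose $\eta$ small in terms of $\epsilon$. Then let $m\to\infty$, so that $E_0\to\infty$.
\end{proof}

\subsection{Consequences and remarks}

Recall that the entanglement of formation $E_F(\rho)$ is the least average of $E$ over the pure state decompositions of $\rho$. We write $\chi(\Phi)$ for the Holevo capacity and $C(\Phi)=\lim_k\chi(\Phi^{\otimes k})/k$ for the classical capacity.

\begin{cor}\label{cor}\
\begin{enumerate}
\item $\alpha_1=0$, and $\alpha_p\to0$ as $p\downarrow1$.
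\item For all $n\ge2$ and $0<\epsilon<1$ there is a unit vector $\Psi$ of $n$ bipartite systems whose marginals $\rho_1,\dots,\rho_n$ all satisfy $E_F(\rho_s)\ge(1-\epsilon)E(\Psi)>0$.
\item For every $\epsilon>0$ there is a channel $\Phi$, with output dimension $d$, such that $\chi(\Phi)<\log d$ and $\log d-C(\Phi)\le\epsilon\,(\log d-\chi(\Phi))$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\Phi$ be as in Theorem \ref{thm:main}.

(1) For a fixed channel, $H_{p,\min}$ is continuous at $p=1$. So both $\alpha_1$ and $\limsup_{p\downarrow1}\alpha_p$ are at most $(1+\epsilon)/n$, and $n$ is arbitrary.

(2) Let $V$ be a Stinespring isometry of $\Phi$, and let $\Psi$ be the image under $V^{\otimes n}$ of an optimal pure input for $\Phi^{\otimes n}$. Each $\rho_s$ is supported on the range of $V$, so $E_F(\rho_s)\ge H_{\min}(\Phi)\ge E(\Psi)/(1+\epsilon)$. Also $E(\Psi)\ge E_F(\rho_s)>0$, since $E_F$ does not increase under local operations.

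(3) Shor's covariant extension $\tilde\Phi$ has the same output space as $\Phi$ and satisfies $\chi(\tilde\Phi^{\otimes k})=k\log d-H_{\min}(\Phi^{\otimes k})$ for all $k$; see \cite[Section 9]{Sh} and \cite[Section 2.3]{Wa}. Use $\tilde\Phi$ with $n$ large.
\end{proof}

\begin{rem}
The channels of Theorem \ref{thm:main} involve a random choice, made in section \ref{sec:rank}, and their dimensions are enormous. Their MOE is a very small fraction of the logarithm of the output dimension. The theorem therefore determines the worst possible ratio between $H_{\min}$ and its regularization, but it does not decide whether $C(\Phi)-\chi(\Phi)$ can be close to $\log d$.
\end{rem}

\end{document}
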